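# Bulk universality for Erdős–Rényi Laplacians at all diverging degrees, with a sharp fixed-energy threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Huang and Landon proved that the Laplacian of $\mathbb G(N,d/N)$ has GOE bulk statistics when $d\ge N^\delta$. We prove GOE gap statistics, and GOE local statistics outside a vanishing set of energies, whenever $d\to\infty$. We also show that universality at every bulk energy has a sharp threshold at $d=\sqrt{\log N}$. The method also extends the known range of bulk universality for the adjacency matrix.

## 1. Introduction

Let $A$ be the adjacency matrix of $\mathbb G(N,p)$ and $L=\operatorname{diag}(\deg)-A$ its Laplacian. Throughout, $p\le1/2$, $d=Np\to\infty$ and $\sigma^2=d(1-p)$. For $\tau\in\{0,1\}$ put
$$U_x=\frac{\deg x-d}{\sigma},\qquad V_x=\tau U_x,\qquad H=\operatorname{diag}(V)-\frac A\sigma .$$
Thus $H=(L-d)/\sigma$ if $\tau=1$, and $H=-A/\sigma$ if $\tau=0$. Let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues of $H$.

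Let $\gamma$ be the centred Gaussian law of variance $\tau$, and let $\rho$ be the density of its free convolution with the semicircle law. The bulk is $\mathbb R$ if $\tau=1$ and $(-2,2)$ if $\tau=0$. Fix any compact interval $J$ in the bulk, and set
$$\Xi_E=\sum_i\delta_{\pi\rho(E)N(\lambda_i-E)} .$$
We write $\mathrm{Sine}_1$ for the GOE bulk process of intensity $1/\pi$, and $\Rightarrow$ for convergence in law in the vague topology.

### Previous results

For the Laplacian with $d\ge N^\delta$, Huang and Landon [HL] proved a local law and universality of gaps and of energy-averaged correlation functions. The general tool for removing the energy average in such polynomial regimes is [LSY]. Rivier [R] proved a bulk local law and delocalization, together with Poisson statistics at the edge. I know of no bulk universality result for the Laplacian with $d=N^{o(1)}$.

For the adjacency matrix, the range $d\ge N^\delta$ is due to [HLY]. The sparsest result is that of Henheik and Knowles [HK]: $\Xi_E\Rightarrow\mathrm{Sine}_1$ for $(\log N)^{2+\delta}\le d\le N^{1-\delta}$.

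For random regular graphs, where degrees do not fluctuate, bulk universality is known for polylogarithmic degree [BH] and for fixed degree [HHW, O].

### New results

**Theorem 1.** Let $\tau\in\{0,1\}$ and let $d\to\infty$ at any rate.

(a) There are deterministic sets $\mathcal E_N\subset J$ of Lebesgue measure $O(d^{-1/40})$ such that $\Xi_{E_N}\Rightarrow\mathrm{Sine}_1$ for every sequence $E_N\in J\setminus\mathcal E_N$.

(b) For $\varphi\in C_c(\mathbb R^n)$, in probability,
$$\frac1N\sum_{i\le N-n:\ \lambda_i\in J}\varphi\Big(\big(\pi\rho(\lambda_i)N(\lambda_{i+k}-\lambda_i)\big)_{k=1}^n\Big)\longrightarrow\varphi_{\rm GOE}\int_J\rho .$$
Here $\varphi_{\rm GOE}$ is the mean of $\varphi$ at the first $n$ positive points of the Palm version of $\mathrm{Sine}_1$.

**Theorem 2 (sharp threshold for the Laplacian).** Let $\tau=1$ and fix $\delta\in(0,1)$.

(a) If $d\ge(1+\delta)\sqrt{\log N}$, then $\Xi_{E_N}\Rightarrow\mathrm{Sine}_1$ for every bounded deterministic sequence $E_N$.

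(b) If $d\le(1-\delta)\sqrt{\log N}$, then every $E\in\mathbb R$ is the limit of a deterministic sequence $E_N$ for which this fails. In fact, with probability tending to one, $E_N$ is an eigenvalue of multiplicity at least $N^{\delta/2}$.

**Theorem 3 (correlation functions).** Let $d/\sqrt{\log N}\to\infty$ and $E_N\in J$. If $\tau=0$, assume also that $\inf_N|E_N|>0$ or that $d/\log N\to\infty$. Then $\Xi_{E_N}\Rightarrow\mathrm{Sine}_1$, and for every $n$ its $n$-point correlation measure converges vaguely to that of $\mathrm{Sine}_1$.

The paper [HL] also covers general edge weights and single gaps with a prescribed index. We do not extend those two statements.

### Method

Our main external input is the following case of a theorem of Bourgade and Huang.

**Theorem BH** [BH, Theorem 1.9]. Let $s(w)=b_N+\sum_{x\in\mu_N}(x-w)^{-1}$, where $b_N$ is a real random variable and $\mu_N$ is a finite random configuration on $\mathbb R$. Suppose that $\mathbb P(\Omega_N)\to1$ and that $s(w)\mathbf 1_{\Omega_N}$ has finite moments of all orders. Suppose that for every $n\ge1$, locally uniformly in $w_1,\dots,w_n\in\mathbb C\setminus\mathbb R$,
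$$\mathbb E\,\mathbf 1_{\Omega_N}\Big[\big(s'(w_1)+s(w_1)^2+1\big)\prod_{j\ge2}s(w_j)+2\sum_{j\ge2}\partial_{w_j}\frac{s(w_1)-s(w_j)}{w_1-w_j}\prod_{l\ne1,j}s(w_l)\Big]\to0. \tag{1}$$
Then $\mu_N\Rightarrow\mathrm{Sine}_1$.

For small $d$ the resolvent entries are not uniformly bounded. We instead bound each individual entry outside an event of probability smaller than every power of $d$, down to the scale $d^\kappa/N$ (Sections 3 and 4). This yields (1) whenever the exceptional vertices carry little spectral mass near $E$ (Section 5). Sections 6 and 7 verify that condition.

Several ingredients are adapted from earlier work:

- typical vertices [ADK];
- bootstrapping in multiplicative steps [BKY];
- high-moment integration by parts [HKR];
- two-resolvent bounds for eigenvector overlaps [CES].

A weak quantum unique ergodicity (QUE) estimate is also used to derive loop equations in [P].

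## 2. Preliminaries

The large parameter is $d$. We write $O(d^{-\infty})$ for a quantity that is $O(d^{-D})$ for every $D$. An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(d^{-\infty})$. We write $X\prec Y$ or $X=O_\prec(Y)$ if $|X|\le d^\varepsilon Y$ w.o.p. for every $\varepsilon>0$. These probability bounds are uniform in vertices and spectral parameters, but the events need not hold simultaneously.

Write $\operatorname{av}_y=N^{-1}\sum_y$ and $\gamma(f)=\int f\,d\gamma$. The trace and Hilbert–Schmidt norms are $\|\cdot\|_1$ and $\|\cdot\|_2$. By passing to subsequences, we may assume that either $d=N^{o(1)}$ or $d\ge N^c$ for some $c>0$.

Let $z=E+\mathrm i\eta$, $M=N\eta$ and $G=(H-z)^{-1}$. The Ward identity is $\operatorname{av}_y|G_{xy}|^2=\operatorname{Im}G_{xx}/M$. It gives $\eta|\partial_\eta G_{xy}|\le(\operatorname{Im}G_{xx}\operatorname{Im}G_{yy})^{1/2}$. This implies *monotonicity*: if $\eta$ is divided by $t\ge1$, then each of $|G_{xx}|$, $\operatorname{Im}G_{xx}$ and $\max(|G_{xx}|,|G_{xy}|,|G_{yy}|)$ changes by a factor of at most $t$.

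Computing $((H-z)G)_{xa}$ and $(H-z)\mathbf 1$ gives
$$(V_x-z)G_{xa}-\delta_{xa}=\frac1\sigma\sum_{y\ne x}(A_{xy}-p)G_{ya}+\frac d\sigma\operatorname{av}_yG_{ya}-\frac p\sigma G_{xa}, \tag{2}$$
$$(d/\sigma+z)\operatorname{av}_yG_{ya}=-N^{-1}-(1-\tau)\operatorname{av}_yU_yG_{ya}. \tag{3}$$
All moments of $U_y$ are bounded, so $\operatorname{av}_y|U_y|^k\prec1$ for every $k$.

Let $F(\zeta)=\int(v-\zeta)^{-1}\gamma(dv)$. The Stieltjes transform of $\rho$ solves $m=F(z+m)$. Put $g_z(v)=(v-z-m(z))^{-1}$.

**Lemma 4.** On $\{E\in J,\ 0\le\eta\le2\}$ the function $m$ is Lipschitz, $\operatorname{Im}m\ge c$, $|1-\gamma(g_z^2)|\ge c$, and
$$|\zeta-m(z)|\le C|\zeta-F(z+\zeta)|\qquad\text{for }\operatorname{Im}\zeta>0. \tag{4}$$

*Proof.* Continuity of $m$ and positivity of $\operatorname{Im}m$ up to the real axis are known [B, HL]. We have $\gamma(|g_z|^2)=\operatorname{Im}m/\operatorname{Im}(z+m)\le1$. Hence
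$$\operatorname{Re}(1-\gamma(g_z^2))\ge2\gamma((\operatorname{Im}g_z)^2)\ge2(\operatorname{Im}m)^2.$$
This also bounds $m'$.

For $\tau=0$, (4) follows from $(\zeta-m)(\zeta-1/m)=(z+\zeta)(\zeta-F(z+\zeta))$ and $\operatorname{Im}(1/m)\le-c$.

For $\tau=1$, $F$ extends to an entire function that is bounded and has positive imaginary part on the closed upper half-plane. By the Schwarz–Pick lemma, $m$ is the only zero of $\zeta-F(z+\zeta)$ there. This zero is simple, so compactness gives (4). ∎

**Lemma 5.** (a) If $f$ is Lipschitz and $I$ is a deterministic vertex set with $|I|\ge d^{1/4}$, then
$$|I|^{-1}\sum_{x\in I}f(V_x)-\gamma(f)\prec\operatorname{Lip}(f)\,d^{-1/8}.$$

(b) For $E\in J$ and $\eta\in[1,2]$, we have $\operatorname{av}_y\operatorname{Im}G_{yy}\ge c$ with probability $1-O(e^{-N})$.

*Proof.* (a) We bound all moments. By convexity and exchangeability it suffices to take $|I|=\lceil d^{1/4}\rceil$. Resample the edges inside $I$ separately for each endpoint. This makes the $V_x$ independent and changes each by at most $|I|/\sigma$. Now apply Rosenthal's inequality and the $L^1$ Berry–Esseen bound.

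(b) Use Bernstein's inequality for the total degree of a set of $\lceil N/4\rceil$ vertices, and a union bound over such sets. With the stated probability, at least $N/2$ vertices satisfy $|U_y|\le C$. For these, Jensen's inequality gives $\operatorname{Im}G_{yy}\ge\eta/(\|(H-E)e_y\|^2+\eta^2)\ge c$. ∎

### Truncated expectations

Call $X$ *tame* if $X\prec d^C$ for some $C$, and then put
$$\hat{\mathbb E}X=\mathbb E\big[X\mathbf 1(|X|\le d^{C+1})\big].$$
Up to errors $O(d^{-\infty})$, which we suppress, $\hat{\mathbb E}$ is independent of $C$, linear and monotone.

For a pair $xy$, let $X^+$ and $X^-$ denote $X$ with this edge inserted and deleted. Put $\Delta_{xy}X=X^+-X^-$. Deleting an edge increases probabilities by a factor of at most $2$, so w.o.p. bounds pass to $X^-$.

**Lemma 6.** Suppose that the $X_y$ are uniformly tame and that $\operatorname{av}_y|X_y|^{3/2}$ is tame. Then $\hat{\mathbb E}\operatorname{av}_yX_y=\operatorname{av}_y\hat{\mathbb E}X_y$. If the variables $X_y^+$, with $xy$ inserted, are also uniformly tame, then
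$$\hat{\mathbb E}\,\frac1\sigma\sum_{y\neq x}(A_{xy}-p)X_y=\frac1N\sum_{y\ne x}\hat{\mathbb E}[\sigma\Delta_{xy}X_y]. \tag{5}$$

*Proof.* Let $\hat X_y=X_y\mathbf 1(|X_y|\le d^C)$ with $C$ large. The proportion of $y$ with $X_y\ne\hat X_y$ has mean $O(d^{-\infty})$. By Markov's and Hölder's inequalities, $\operatorname{av}_y|X_y-\hat X_y|\prec d^{-D}$ for all $D$. This proves the first claim.

The probability that $X_y\ne\hat X_y$ for some neighbour $y$ of $x$ is at most $p\sum_y\mathbb P(|X_y^+|>d^C)=O(d^{-\infty})$. So we may replace $X_y$ by $\hat X_y$ in (5). It then follows from the exact identity $\mathbb E(A_{xy}-p)\hat X_y=p(1-p)\mathbb E\Delta_{xy}\hat X_y$. ∎

In all our applications, the hypothesis on the average follows from the Ward identity and Hölder's inequality.

Define derivations by
$$\partial_xG_{ab}=-G_{ax}G_{xb},\qquad\partial_{xy}G_{ab}=G_{ax}G_{yb}+G_{ay}G_{xb},$$
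$$\partial_xf(V_a)=\delta_{xa}f'(V_a),\qquad\partial_{xy}f(V_a)=0.$$
The matrix $H^+-H^-$ is supported on $\{x,y\}^2$ and has norm at most $2/\sigma$. So if the entries of $G$ are $O_\prec(\Gamma)$ with $1\le\Gamma\le d^{1/10}$, the resolvent expansion around $H^-$ gives
$$G^\pm_{ab}-G_{ab}\prec\Gamma^2/\sigma,\qquad\sigma\Delta_{xy}G_{ab}=(\tau\partial_x+\tau\partial_y+\partial_{xy})G_{ab}+O_\prec(\Gamma^3/\sigma). \tag{6}$$

## 3. Removing vertices

In this section $d^{5000}\le M\le N$. Put $\Lambda=M^{1/50}$ and $\omega=\Lambda^{-20}$.

Let $T$ be a vertex set with $|T|\le\Lambda$. For $x\in T$, let $S_x$ be the set of neighbours of $x$ outside $T$, and let $S=\bigcup_xS_x$. Call $T$ *separated* if $|S|\le\Lambda$ and no two vertices of $T$ are adjacent or have a common neighbour.

Define $\tilde H$ and $\tilde G$ from the graph induced on $T^c$, with the same $d$ and $\sigma$. If $T$ is separated, $H-(\tilde H\oplus0)$ has rank at most $2\Lambda$. The difference of the resolvents therefore has trace norm at most $4\Lambda/\eta=4N\Lambda^{-49}$. Hence
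$$y\notin T\ \text{ and }\ |G_{yy}-\tilde G_{yy}|\le\Lambda^{-8}\qquad\text{for all but }N\Lambda^{-40}\text{ vertices }y. \tag{7}$$

Put $t_y=(\sigma+\tau\tilde G_{yy})^{-1}$ and $\psi_y=\sqrt\eta\,\tilde Ge_y$, so that $\langle\psi_y,\psi_{y'}\rangle=\operatorname{Im}\tilde G_{yy'}$. Let $P_B$ be the orthogonal projection onto the span of $\{\psi_b:b\in B\}$.

Call $y$ *admissible* if $|\tilde G_{yy}|\le\Lambda$ and $|t_y|\le\Lambda$. A set $S'$ of admissible vertices is *decoupled from $B$* if
$$\|P_B\psi_y\|\le\omega,\qquad\|P_Be_y\|\le\omega\sqrt\eta,\qquad|\tilde G_{yy'}|\le\omega \tag{8}$$
for all $y\in S'$ and $y'\in S'\setminus\{y\}$. The next lemma assumes no bound on the resolvent entries at $B$.

**Lemma 7.** Let $T$ be separated and $S=B\sqcup S'$, with $S'$ decoupled from $B$. Let $T'=\{x\in T:S_x\cap S'\ne\emptyset\}$, and assume that
$$W_x:=\sum_{y\in S_x\cap S'}|t_y|^2\operatorname{Im}\tilde G_{yy}\ge\Lambda^{-4}\qquad\text{for }x\in T'.$$
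Then for $x,a\in T'$,
$$W_x|G_{xa}|^2\le2\operatorname{Im}G_{aa},\qquad|G_{xa}|\le2(W_xW_a)^{-1/2}. \tag{9}$$
If moreover $S_a\subset S'$, then
$$(V_a-z-\Sigma_a)G_{aa}=1+O(\Lambda^{-1}),\qquad\Sigma_a:=\sigma^{-1}\sum_{y\in S_a}t_y\tilde G_{yy}. \tag{10}$$

*Proof.* Let $v=Ge_a$. For $y\in S$, let $x(y)$ be its neighbour in $T$ and put $c_y=(v(x(y))-\tau v(y))/\sigma$. Then $(\tilde H-z)v|_{T^c}=\sum_{y\in S}c_ye_y$, so
$$\sqrt\eta\,v|_{T^c}=u+\sum_{y\in S'}c_y\psi_y,\qquad u\in\operatorname{ran}P_B .$$
Let $\nu=\|u\|+\max_{x\in T'}|v(x)|$ and $c_*=\max_{S'}|c_y|$. By (8), for $y\in S'$,
$$v(y)=\tilde G_{yy}c_y+r_y,\qquad|r_y|\le\omega(\nu+\Lambda c_*).$$
Hence $c_y=t_yv(x(y))-\tau t_yr_y$. It follows that $c_*\le2\Lambda\nu$ and $|r_y|\le3\Lambda^2\omega\nu$.

Expanding the squared norm and using (8) again,
$$\operatorname{Im}G_{aa}=\eta\|v\|^2\ge Q-C\Lambda^6\omega\nu^2,\qquad Q:=\|u\|^2+\sum_{x\in T'}W_x|v(x)|^2 .$$
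Since $\nu^2\le2\Lambda^4Q$, we get $Q\le2\operatorname{Im}G_{aa}$. This gives the first bound in (9). Taking $x=a$ gives $|G_{aa}|\le2/W_a$. The second bound follows, as does $\nu\le3\Lambda^4$.

For (10), insert $v(y)=t_y\tilde G_{yy}v(a)+O(\Lambda^4\omega\nu)$ into $(V_a-z)v(a)-\sigma^{-1}\sum_{y\in S_a}v(y)=1$. ∎

**Lemma 8.** Fix $\tilde G$, a set $B_0$ with $|B_0|\le\Lambda$, and an integer $1\le j\le\Lambda$. Let $S^0$ be a random set of admissible vertices such that $\mathbb P(Y\subset S^0)\le(\Lambda/N)^{|Y|}$ for every set $Y$. With probability at least $1-\Lambda^{-j}$, one can move at most $2(j-1)$ vertices from $S^0$ to $B_0$ so that the remainder is decoupled from the enlarged set.

*Proof.* Start with $B=B_0$. As long as a remaining vertex or pair violates (8), move it to $B$. During the first $j$ steps, $|B|\le3\Lambda$.

We have $\sum_y\|P_B\psi_y\|^2\le|B|/\eta$ and $\sum_y\|P_Be_y\|^2\le|B|$. So for each such $B$ there are at most $6N\Lambda^{-9}$ violating vertices. By the Ward identity there are at most $N^2\Lambda^{-9}$ violating admissible pairs.

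A union bound over the possible sequences of moves shows that $j$ steps occur with probability at most $(6\Lambda^{-8}+\Lambda^{-7})^j\le\Lambda^{-j}$. ∎

## 4. A local law for every diverging degree

Choose $c_1\in(0,1)$ such that $\operatorname{Im}m\ge2c_1$ in Lemma 4 and Lemma 5(b) holds with $c=c_1$. Put
$$K=10/c_1,\qquad q=e^{-c_2d}+\Lambda^{-1/10},$$
where $c_2\in(0,1/3)$ is a small constant depending only on $c_1$. Note that $q\le2d^{-10}$ when $M\ge d^{5000}$. Let $\mathcal G(M)$ be the event that, at $z=E+\mathrm iM/N$:

1. at most $qN$ vertices have $|G_{yy}|>K$;
2. $\operatorname{av}_y\operatorname{Im}G_{yy}\mathbf 1(|G_{yy}|\le K)\ge c_1$;
3. at most $q^{1/2}N$ vertices have $\operatorname{Im}G_{yy}<d^{-2}$.

**Proposition 9.** Let $d=N^{o(1)}$. Uniformly for $E\in J$ and $d^{5000}\le M\le N$, we have $\mathbb P(\mathcal G(M)^c)=O(M^{-D})$ for every $D$. Moreover, $|G_{xy}|\le K$ w.o.p.

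*Proof.* Call a probability *negligible* if it is $O(M^{-D})$ for every $D$. Let $\mathcal G'$ be the event that properties 1 and 2 hold at $2M$. Lemma 5(b) gives these properties for $\eta\in[1,2]$. Summing over dyadic scales, it therefore suffices to show that $\mathbb P(\mathcal G'\setminus\mathcal G(M))$ is negligible.

*Sampling.* Let $T$ be an independent uniform set of $k=\lfloor\sqrt\Lambda\rfloor$ vertices. Let $\mathcal R$ be the event that $T$ is separated and that each of
$$\mathbf 1(|G_{xx}|>K),\qquad\mathbf 1(\operatorname{Im}G_{xx}<d^{-2}),\qquad G_{xx}\mathbf 1(|G_{xx}|\le2K)$$
has an average over $T$ within $k^{-1/3}$ of its average over all vertices.

Outside an event of negligible probability, the mean degree is at most $2d$ and the maximal degree is at most $N^{1/10}$. Given such a graph, $\mathcal R$ has probability at least $1/2$, by Markov's and Chebyshev's inequalities. So it suffices to bound $\mathbb P((\mathcal R\cap\mathcal G')\setminus\mathcal G(M))$. By exchangeability we may now take $T=\{1,\dots,k\}$.

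*Conditioning.* Put
$$m^\circ=\operatorname{av}_yG_{yy}\mathbf 1(|G_{yy}|\le2K),\qquad\mathcal A=\{y\notin T:|\tilde G_{yy}|\le3K\},\qquad\tilde m=\frac1N\sum_{y\in\mathcal A}\tilde G_{yy}.$$
On $\mathcal R\cap\mathcal G'$, monotonicity and (7) give $\tilde m=m^\circ+o(1)$, $|\mathcal A|\ge(1-2q)N$ and $\operatorname{Im}\tilde m\ge c_1/3$. Condition on a graph on $T^c$ with the last two properties. The sets $S_x$ are then independent, and each contains every vertex of $T^c$ independently with probability $p$.

Call $x\in T$ *regular* if $\sum_{y\in S_x\cap\mathcal A}\operatorname{Im}\tilde G_{yy}\ge c_1d/4$. By Chernoff's bound this fails with probability at most $e^{-c_2d}$; this fixes $c_2$.

Reveal which vertices are regular, all sets $S_x\setminus\mathcal A$, and the whole of $S_x$ for irregular $x$. Let $B_0$ be the union of the revealed sets. On $\mathcal R$ we have $|B_0|\le\Lambda$. The set $S^0=\bigcup_{x\text{ regular}}(S_x\cap\mathcal A)$ conditionally satisfies
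$$\mathbb P(Y\subset S^0)\le(2kp)^{|Y|}\le(\Lambda/N)^{|Y|}.$$
Apply Lemma 8 with $j=\lceil\sqrt d\rceil$. Its failure probability is negligible. Every regular $x$ then has
$$W_x\ge\frac{c_1d/4-6Kj}{(\sigma+3K)^2}\ge\frac{c_1}5 .$$
By (9),
$$|G_{xa}|\le K\qquad\text{for regular }x,a. \tag{11}$$

*Conclusion.* Given the graph on $T^c$, Hoeffding's inequality shows that the average over $T$ of a bounded function of $S_x$ is within $k^{-1/3}$ of its mean, up to negligible probability. Together with (11) and $\mathcal R$, this proves property 1.

In the same way, all but a proportion $3qd$ of the vertices $x\in T$ are regular, satisfy $S_x\subset\mathcal A$ and $|S_x|\le2d$, and lost no neighbour in Lemma 8. For these, (10) gives $|G_{xx}|\ge c/\sigma$. Then (9) gives $\operatorname{Im}G_{xx}\ge c/d$. This proves property 3.

For the same vertices, $\Sigma_x=\sigma^{-2}\sum_{y\in S_x\cap\mathcal A}\tilde G_{yy}+o(1)$. This normalized sum has mean $\tilde m+o(1)$ and variance $O(1/d)$. Also, the law of $\tau(|S_x|-d)/\sigma$ tends to $\gamma$. So (10), Hoeffding's inequality and $\mathcal R$ give $m^\circ=F(z+\tilde m)+o(1)$. By (4), $m^\circ=m(z)+o(1)$. With property 1, this proves property 2.

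Finally, $\mathcal G'$ holds, $T$ is separated, and vertices $1,2$ are regular, all w.o.p. The proof of (11) used no other part of $\mathcal R$, so it gives the last assertion. ∎

**Theorem 10 (local law).** Fix $\kappa>0$. Uniformly for $E\in J$ and $d^\kappa\le M\le N$,
$$G_{xa}-\delta_{xa}g_z(V_x)\prec\Psi:=M^{-1/4}+d^{-1/16}.$$
Consequently, by monotonicity, $G_{xa}\prec1$ for $c\le M\le N$, for every fixed $c>0$.

*Proof.* We may assume $\kappa\le1/4$. Let $I=\{1,\dots,\lceil d^{1/4}\rceil\}$ and $\hat m=|I|^{-1}\sum_{x\in I}G_{xx}$. Suppose that at $z$, for some $1\le\Gamma\le d^{\kappa/100}$,
$$G_{xa}\prec\Gamma\ \text{ for all }x,a,\qquad(\operatorname{Im}\hat m)^{-1}\prec\Gamma. \tag{12}$$
Put
$$Z=(V_x-z-\hat m)G_{xa}-\delta_{xa},\qquad\Phi=Z^{n-1}\bar Z^n,\qquad\theta=\Gamma^3/\sigma.$$
Then $Z\prec\Gamma^2$, and $Z^\pm-Z\prec\theta$ by (6). Write $\Delta_{xy}(G_{ya}\Phi)=(\Delta_{xy}G_{ya})\Phi^-+G_{ya}^+\Delta_{xy}\Phi$. By (6),
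$$\sigma\Delta_{xy}(G_{ya}\Phi)=G_{yy}G_{xa}\Phi+O_\prec\Big(\Gamma^5\big(|G_{xy}|+|G_{ya}|+\sigma^{-1}\big)(|Z|+\theta)^{2n-2}\Big).$$

Multiply (2) by $\Phi$ and apply (5). Three observations control the result.

- By Lemma 6 and the Ward identity, the factor $|G_{xy}|+|G_{ya}|$ averages to $O_\prec((\Gamma/M)^{1/2})$.
- By (3), the last two terms of (2) are $O_\prec((\Gamma/M)^{1/2}+\Gamma/\sigma)$.
- In the main term we may truncate $G_{yy}$ at $d^\varepsilon\Gamma$ before averaging over $y$. By exchangeability and Hoeffding's inequality for sampling without replacement, the truncated average is $\hat m+O_\prec(d^\varepsilon\Gamma d^{-1/8})$.

The main term thus cancels the term $\hat mG_{xa}$ in $Z$, and
$$\hat{\mathbb E}|Z|^{2n}\prec\Gamma^6\Psi^2\,\hat{\mathbb E}(|Z|+\theta)^{2n-2}.$$
Since $n$ is arbitrary, Hölder's and Markov's inequalities give $Z\prec\Gamma^3\Psi$. Therefore
$$G_{xa}=\frac{\delta_{xa}}{V_x-z-\hat m}+O_\prec(\Gamma^4\Psi).$$
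Average over $x=a\in I$, using Lemma 5(a) on a net of $d^C$ possible values of $\hat m$. This gives $\hat m-F(z+\hat m)\prec\Gamma^4\Psi$.

By (4), $\hat m-m\prec\Gamma^4\Psi\le d^{-\kappa/5}$. Hence (12) holds with $\Gamma=1$. Repeating the argument with $\Gamma=1$ proves the theorem at $z$. By monotonicity, (12) then holds with $\Gamma=d^{\kappa/100}$ at all heights between $\eta d^{-\kappa/100}$ and $\eta$.

It remains to start the iteration. If $d=N^{o(1)}$, Proposition 9 and sampling give (12) with $\Gamma=1$ for all $M\ge d^{5000}$. If $d\ge N^c$, Lemma 5(b) and sampling give it at $\eta=1$. In both cases a bounded number of steps reaches $M=d^\kappa$. ∎

## 5. Universality when no spectral mass is lost

Fix $E=E_N\in J$ and a constant $C_*\ge1$. Define
$$Y_x=\operatorname{Im}G_{xx}(E+\mathrm i/N),\qquad\mathcal D=\operatorname{av}_xY_x\mathbf 1(Y_x>d^{C_*}).$$

**Proposition 11.** (a) Suppose that, for some fixed $\beta\in(0,1/16]$, the event $\Omega=\{\mathcal D\le d^{-4\beta}\}$ has probability $1-O(d^{-4\beta})$. Then $\Xi_E\Rightarrow\mathrm{Sine}_1$.

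(b) If $\mathbb E\mathcal D^k=O(1/d)$ for every $k\ge1$, then (a) applies and all correlation measures converge.

In this section $G(w)$ denotes the resolvent at $E+w/N$. Unless stated otherwise, $|w|\le d^\beta$ and $|\operatorname{Im}w|\ge c$ for an arbitrary fixed $c>0$. All entries are then $O_\prec(1)$.

Write $m=m(E)$ and $g=g_E$. A *weight* is a polynomial in $v$, $g(v)$ and $\overline{g(v)}$ with bounded degree and coefficients. We abbreviate $f_x=f(V_x)$. An *observable* is a polynomial of bounded size in resolvent entries $G_{ab}(w)$, at various $w$, and weights $f_a$. A vertex label is *fresh* if it differs from all labels used so far.

### 5.1 Schwinger–Dyson equations

**Lemma 12.** For an observable $\Phi$ and a fresh label $y$, up to errors $O_\prec(1/\sigma)$,
$$\hat{\mathbb E}[G_{ya}\Phi]=0, \tag{13}$$
$$\hat{\mathbb E}\big[((V_x-E)G_{xa}-\delta_{xa})\Phi\big]=\hat{\mathbb E}\big[\partial_{xy}(G_{ya}\Phi)+V_yG_{ya}\Phi\big], \tag{14}$$
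$$\hat{\mathbb E}\big[(G_{xa}-\delta_{xa}g_x)\Phi\big]=\hat{\mathbb E}\,g_x\Big[\big((G_{yy}-m)G_{xa}+G_{xy}G_{ya}+V_yG_{ya}\big)\Phi+G_{ya}\partial_{xy}\Phi\Big]. \tag{15}$$

*Proof.* By exchangeability, all fresh labels give the same value. The boundedly many other labels contribute $O_\prec(1/N)$ to an average over $y$. So (13) follows from Lemma 6 and (3).

By (2), (3), (5) and (6), the left side of (14) equals
$$\hat{\mathbb E}\big[(\tau\partial_x+\tau\partial_y+\partial_{xy})(G_{ya}\Phi)-(1-\tau)U_yG_{ya}\Phi\big]+O_\prec(1/\sigma).$$
Every term of $\partial_x(G_{ya}\Phi)$ contains $y$ exactly once, so it is negligible by (13).

Next use $U_y=\sigma^{-1}\sum_{y'\ne y}(A_{yy'}-p)-p/\sigma$ and (5). With $y'$ fresh,
$$\hat{\mathbb E}[U_yG_{ya}\Phi]=\hat{\mathbb E}\big[(\tau\partial_y+\tau\partial_{y'}+\partial_{yy'})(G_{ya}\Phi)\big]+O_\prec(1/\sigma).$$
The terms from $\partial_{y'}$ contain $y$ exactly once, and those from $\partial_{yy'}$ contain $y'$ exactly once. So $\tau\partial_y(G_{ya}\Phi)$ may be replaced by $U_yG_{ya}\Phi$. This proves (14). Replacing $\Phi$ by $g_x\Phi$ gives (15). ∎

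### 5.2 From entries to traces

Put $\xi_\alpha=N(\lambda_\alpha-E)$ and $R(w)=G(w)/N$, so that $R(w)$ has eigenvalues $(\xi_\alpha-w)^{-1}$. Let $\mathbf e=N^{-1/2}\mathbf 1$.

Let $\hat V_x=V_x\mathbf 1(|V_x|\le\log d)$, which equals $V_x$ w.o.p. In matrix expressions, $\hat V$ is the corresponding diagonal matrix and a weight $f$ means $f(\hat V)$. These matrices have norm $O_\prec(1)$. Define
$$r_x=\operatorname{Re}G_{xx}(\mathrm i)\,\mathbf 1(|G_{xx}(\mathrm i)|>d),\qquad\langle f\rangle_w=\operatorname{av}_xf(\hat V_x)\big(G_{xx}(w)-r_x\big).$$
Thus $\langle f\rangle_w-\operatorname{Tr}fR(w)$ does not depend on $w$. Write $\mathbb E_\Omega$ for expectation conditional on $\Omega$.

Consider a monomial in which each label occurs at most twice as a resolvent index. View its labels as vertices and its resolvent entries as edges. Assign to each connected component the following value, where the $f$'s are the weights at its vertices.

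| Component | Value |
|---|---|
| isolated vertex | $\gamma(f)$ |
| loop | $\langle f\rangle_w$ |
| cycle of length $k\ge2$ | $\operatorname{Tr}f_1R(w_1)\cdots f_kR(w_k)$ |
| path of length $k\ge1$ | $\mathbf e^{\mathsf T}f_0R(w_1)f_1\cdots R(w_k)f_k\mathbf e$ |

**Lemma 13.** On $\Omega$, these values are $O_\prec(1)$ and are deterministically bounded by a power of $d$. Moreover,
$$\hat{\mathbb E}[\text{monomial}]=\mathbb E_\Omega[\text{product of the values of its components}]+O_\prec(d^{-\beta}).$$

*Proof.* Let $\chi(w)=1+|w-\mathrm i|/|\operatorname{Im}w|$. The spectral theorem gives, for all nonreal $w,w'$,
$$\operatorname{av}_y|G_{xy}(w)|^2\le\chi(w)^2Y_x,\qquad|G_{xy}(w)-G_{xy}(w')|\le|w-w'|\chi(w)\chi(w')\sqrt{Y_xY_y}. \tag{16}$$
Since $\operatorname{av}_xY_x\le2d^{C_*}$ on $\Omega$, the deterministic bounds follow.

Let $\hat G_{xy}=G_{xy}\mathbf 1(|G_{xy}|\le d)$. We claim that on $\Omega$,
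$$\operatorname{av}_x|G_{xx}(w)-r_x-\hat G_{xx}(w)|+\|R(w)-\hat G(w)/N\|_2^2\prec d^{-2\beta}. \tag{17}$$
Let $\mathcal B$ be the set of $x$ for which $|G_{xx}|>\sqrt d$ at one of the points $\mathrm i$, $w$, $\mathrm id$. By Theorem 10, $\mathbb E|\mathcal B|/N=O(d^{-\infty})$. Hence $\operatorname{av}_xY_x\mathbf 1_{x\in\mathcal B}\prec d^{-4\beta}$ on $\Omega$.

In the first term of (17), only $x\in\mathcal B$ contribute. Each contributes at most $Cd^{2\beta}Y_x+2d$, by (16). This bounds the first term.

In the second term, rows and columns in $\mathcal B$ contribute $O_\prec(d^{-2\beta})$, again by (16). For $x,y\notin\mathcal B$ we have $|G_{xy}(w)|\le|G_{xy}(\mathrm id)|+d^2$. The proportion of pairs with $G_{xy}(w)\ne\hat G_{xy}(w)$ has mean $O(d^{-\infty})$. Finally, by the Ward identity and (16),
$$\|R(\mathrm id)\|_2^2\le d^{-1/2}+4\operatorname{av}_xY_x\mathbf 1_{x\in\mathcal B}\prec d^{-4\beta}.$$
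This proves (17).

By exchangeability, $\hat{\mathbb E}[\text{monomial}]$ equals, up to $O_\prec(1/N)$, the expectation of its average over all labellings, with $G,V$ replaced by $\hat G,\hat V$. This average is $O_\prec(1)$ and polynomially bounded. So conditioning on $\Omega$ costs $O_\prec(d^{-4\beta})$.

The average factorizes over components. Now use (17), Lemma 5(a), and the bounds $\|\hat G/N\|_2\prec1$ and $\operatorname{av}_x|\hat G_{xx}|\prec1$. ∎

Until the proof of Proposition 11(b), we work on $\Omega$. By the deterministic bounds, estimates with $\prec$ pass to moments.

Since $\operatorname{Im}\langle1\rangle_{\mathrm it}=\sum_\alpha t/(\xi_\alpha^2+t^2)\prec1$, we have for $1\le t\le d^\beta$
$$\#\{\alpha:|\xi_\alpha|\le t\}\prec t,\qquad\sum_\alpha(\xi_\alpha^2+t^2)^{-1}\prec t^{-1}. \tag{18}$$
For $\operatorname{Im}w>0$ put $\Theta_f(w)=\langle f\rangle_w-\gamma(fg)$. Theorem 10, (17) and Lemma 5(a) give
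$$\Theta_f(w)\prec(\operatorname{Im}w)^{-1/4}\qquad\text{for }\operatorname{Im}w\ge d^{\beta/20}. \tag{19}$$

### 5.3 A weak QUE estimate

Let $h(v)=v-E-2\operatorname{Re}m$, so that $h=1/g-\bar m$. Since $\gamma(g)=m$ and $\gamma(|g|^2)=1$,
$$\gamma(h|g|^2)=0,\qquad\gamma(hg)=1-|m|^2. \tag{20}$$

**Lemma 14.** Locally uniformly for $\operatorname{Im}w>0$,
$$\mathbb E_\Omega\big|\langle h\rangle_w-1+|m|^2\big|\prec d^{-\beta/80}.$$

*Proof.* Set $M=d^{\beta/10}$. We use (15), translated by Lemma 13. The errors from these two results are $O_\prec(M^{-10})$, and we omit them.

In Steps 1–3, $w$ ranges over a disc $|w-\mathrm iM|\le\theta M$, for any fixed $\theta<1$. There $\|R\|\le C/M$ and $\|R\|_2^2\prec1/M$.

*Step 1: variance of $\Theta_f$.* In (15) take $a=x$ and $\Phi=f_x\overline{(f_bG_{bb}-\gamma(fg))}$, with $b$ fresh. We obtain
$$\mathbb E_\Omega|\Theta_f|^2=\mathbb E_\Omega\Big[\big(\Theta_1\langle fg\rangle_w+\operatorname{Tr}fgR^2+\mathbf e^{\mathsf T}\hat VRfg\,\mathbf e\big)\bar\Theta_f+2\operatorname{Tr}fgR\bar R\bar f\bar R\Big].$$
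The second and third terms in parentheses are $O_\prec(M^{-1})$, and the last trace is $O_\prec(M^{-2})$. By (19), $\langle fg\rangle_w=\gamma(fg^2)+O_\prec(M^{-1/4})$.

First take $f=1$ and use $|1-\gamma(g^2)|\ge c$. Then take general $f$. This gives
$$\mathbb E_\Omega|\Theta_f|^2\prec M^{-2}. \tag{21}$$

*Step 2: the degree vector.* Let $\Upsilon=\mathbf e^{\mathsf T}\hat VR\hat V\mathbf e$. In (15) take $\Phi=V_aV_bV_{b'}\bar G_{bb'}$, with $x,a,b,b'$ distinct. The left side is negligible by (13). The terms on the right are as follows.

- The term with $V_yG_{ya}$ gives $m\,\mathbb E_\Omega|\Upsilon|^2$.
- The term with $G_{yy}-m$ gives $\Theta_1$ times two paths of length one. Its mean is $O_\prec(M^{-3})$ by (21).
- Every other term is a product of paths of total length three, so it is $O_\prec(M^{-3})$.

Hence $\mathbb E_\Omega|\Upsilon|^2\prec M^{-3}$. Since $\|R\hat V\mathbf e\|^2=\operatorname{Im}\Upsilon/\operatorname{Im}w$,
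$$\mathbb E_\Omega\|R\hat V\mathbf e\|\prec M^{-5/4}. \tag{22}$$

*Step 3: mean of $\Theta_f$.* Note that $\operatorname{Tr}fR^2=\Theta_f'$. Taking $a=x$ and $\Phi=f_x$ in (15) gives
$$\mathbb E_\Omega\Theta_f=\gamma(fg^2)\,\mathbb E_\Omega\Theta_1+\mathbb E_\Omega\big[\Theta_1\Theta_{fg}+\Theta_{fg}'+\mathbf e^{\mathsf T}\hat VRfg\,\mathbf e\big].$$
The last expectation is $O_\prec(M^{-5/4})$, by (21), Cauchy's estimate and (22). Taking $f=1$ first, we get $\mathbb E_\Omega\Theta_f\prec M^{-5/4}$ for every weight. By Cauchy's estimate again,
$$\mathbb E_\Omega\operatorname{Tr}fR^2\prec M^{-9/4}. \tag{23}$$

*Step 4: overlaps.* Let $R=R(\mathrm iM)$ and $R'\in\{R,\bar R\}$, and put
$$\mathcal Q=\mathbb E_\Omega\operatorname{Tr}(h\operatorname{Im}R)^2=M^2\,\mathbb E_\Omega\|RhR'\|_2^2 .$$
Split the first factor of $RhR'$ spectrally at $|\xi_\alpha|=t:=M^{3/2}$. By (18),
$$\|RhR'\|_1\prec t^{1/2}\|RhR'\|_2+(tM)^{-1/2}.$$
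Therefore
$$\big(\mathbb E_\Omega\|RhR'\|_1^2\big)^{1/2}\prec M^{-1/4}\mathcal Q^{1/2}+M^{-5/4}. \tag{24}$$

Write $R'=R(w')$. In (15) take $a\ne x$ and $\Phi=h_xh_aG_{xa}(w')$. Then $\mathbb E_\Omega\operatorname{Tr}hRhR'$ equals
$$\mathbb E_\Omega\Big[\Theta_1\operatorname{Tr}ghRhR'+\operatorname{Tr}gh(R+R')RhR'+\mathbf e^{\mathsf T}\hat VRhR'gh\,\mathbf e+\langle gh\rangle_{w'}\operatorname{Tr}RhR'\Big].$$
If $R'=\bar R$, then $\langle gh\rangle_{w'}=\overline{\Theta_{\bar gh}}$ by (20). If $R'=R$, then $\langle gh\rangle_{w'}=\gamma(g^2h)+\Theta_{gh}$, and the constant part is controlled by (23).

Using (21), (22) and (24) for all other terms, we get in both cases
$$\mathbb E_\Omega\operatorname{Tr}hRhR'\prec M^{-5/4}\mathcal Q^{1/2}+M^{-9/4}.$$
Since $2\mathcal Q=\operatorname{Re}\mathbb E_\Omega\operatorname{Tr}(hRh\bar R-hRhR)$, it follows that $\mathcal Q\prec M^{-9/4}$. Let $h_{\alpha\alpha}$ be the diagonal entries of $h$ in an orthonormal eigenbasis of $H$. Then
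$$\mathbb E_\Omega\sum_{|\xi_\alpha|\le M}h_{\alpha\alpha}^2\le4M^2\mathcal Q\prec M^{-1/4}. \tag{25}$$

*Step 5: the microscopic scale.* Now let $w$ lie in a fixed compact subset of the upper half-plane. Then
$$\langle h\rangle_w-\langle h\rangle_{\mathrm i\sqrt M}=\sum_\alpha h_{\alpha\alpha}\Big(\frac1{\xi_\alpha-w}-\frac1{\xi_\alpha-\mathrm i\sqrt M}\Big).$$
By (18), the terms with $|\xi_\alpha|>M$ contribute $O_\prec(M^{-1/2})$. By Cauchy–Schwarz, (18) and (25), the others contribute $O_\prec(M^{-1/8})$ in $L^1$. Finally, $\langle h\rangle_{\mathrm i\sqrt M}=1-|m|^2+O_\prec(M^{-1/8})$ by (19) and (20). ∎

### 5.4 Proof of Proposition 11

(a) Put $\mathsf S(w)=\langle1\rangle_w-\operatorname{Re}m$. By complex conjugation, it suffices to verify (1) when $\operatorname{Im}w_1>0$.

Apply (14) at $w_1$ with $a=x$ and $\Phi=\prod_{j=2}^n(G_{b_jb_j}(w_j)-\operatorname{Re}m)$, where the $b_j$ are fresh. The term $V_yG_{yx}\Phi$ is negligible by (13), applied to the label $x$. By Lemma 13,
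$$\mathbb E_\Omega\Big[\big(\langle1\rangle_{w_1}^2-\langle v-E\rangle_{w_1}+1+\mathsf S'(w_1)\big)\prod_{j\ge2}\mathsf S(w_j)+2\sum_{j\ge2}\operatorname{Tr}\big(R(w_1)R(w_j)^2\big)\prod_{l\ne1,j}\mathsf S(w_l)\Big]=o(1).$$
We have $\langle v-E\rangle_w=\langle h\rangle_w+2(\operatorname{Re}m)\langle1\rangle_w$ and $\mathsf S(w_j)\prec1$. So Lemma 14 lets us replace the first parenthesis by $\mathsf S(w_1)^2+(\operatorname{Im}m)^2+\mathsf S'(w_1)$. Moreover,
$$\operatorname{Tr}\big(R(w_1)R(w_j)^2\big)=\partial_{w_j}\frac{\mathsf S(w_1)-\mathsf S(w_j)}{w_1-w_j}.$$
Thus $s(w)=\mathsf S(w/\operatorname{Im}m)/\operatorname{Im}m$ satisfies (1). Since $\operatorname{Im}m=\pi\rho(E)$, the function $s$ is the Stieltjes transform of $\Xi_E$ plus a real random constant. Theorem BH now gives (a).

(b) Markov's inequality gives the hypothesis of (a) with $\beta=1/16$.

In (1), take $w_1=\mathrm i$, and let the other variables be $k-2$ copies of $\mathrm i$ and $k$ copies of $-\mathrm i$. Each derivative that occurs is at most $\operatorname{Im}s(\mathrm i)$ in modulus. Hence
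$$\mathbb E_\Omega|s(\mathrm i)|^{2k}\le C_k\big(1+\mathbb E_\Omega|s(\mathrm i)|^{2k-1}\big),$$
so these moments are bounded.

We also have $\operatorname{Im}s(\mathrm i)\le C\operatorname{av}_xY_x$. All moments of the right side are $O_\prec(1)$, by Theorem 10 and the hypothesis. By Cauchy–Schwarz, $\Omega^c$ therefore contributes $o(1)$ to each moment of $\operatorname{Im}s(\mathrm i)$.

The number of points of $\Xi_E$ in a fixed bounded interval is at most $C\operatorname{Im}s(\mathrm i)$, so it has bounded moments of all orders. Together with (a), this gives convergence of the correlation measures. ∎

## 6. Proof of Theorem 1

(a) Let $\eta=\sqrt d/N$ and $\eta'=d^{-1/2}\ge\eta$. Put
$$u(E)=\operatorname{Im}G_{11}(E+\mathrm i\eta),\qquad\mathfrak d(E)=\mathbb E\,u(E)\mathbf 1(u(E)>d).$$
By Theorem 10 and Lemma 5(a), locally uniformly in the bulk,
$$\mathbb Eu(E)=\pi\rho(E)+\mathfrak d(E)+O(d^{-1/20}),\qquad\mathbb E\operatorname{Im}G_{11}(E+\mathrm i\eta')=\pi\rho(E)+O(d^{-1/20}).$$
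The second formula has no tail term because $|G_{11}|\le\sqrt d$ at height $\eta'$.

Take a smooth $f\ge0$, compactly supported in the bulk and equal to $1$ near $J$. Its Poisson extensions at heights $\eta$ and $\eta'$ differ uniformly by $O(\eta')$. The spectral measure at a vertex has mass one, so
$$\int f(E)\big(u(E)-\operatorname{Im}G_{11}(E+\mathrm i\eta')\big)\,dE=O(\eta').$$
Therefore $\int f\mathfrak d=O(d^{-1/20})$.

Write $Y(E)=\operatorname{Im}G_{11}(E+\mathrm i/N)$. If $|E-E'|\le\eta$, then $Y(E)\le C\sqrt d\,u(E')$. So $Y(E)>d^2$ forces $u(E')>d$. The Poisson formula also gives $\eta^{-1}\int_{|E-E'|\le\eta}Y(E)\,dE\le Cu(E')$. By Fubini's theorem,
$$\int_J\mathbb E\,Y(E)\mathbf 1(Y(E)>d^2)\,dE\le C\int f\mathfrak d=O(d^{-1/20}).$$
The integrand on the left is $\mathbb E\mathcal D$ with $C_*=2$. Let $\mathcal E_N$ be the set where it exceeds $d^{-1/40}$. This set has measure $O(d^{-1/40})$. Outside it, Proposition 11(a) applies with $4\beta=1/80$.

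(b) Take a continuous, compactly supported $\phi\ge0$ with integral $\pi$. For $\ell\ge1$ and an ordered configuration $\Xi=(x_i)$, put
$$T_\varphi(\Xi)=\sum_i\ell^{-1}\phi(x_i/\ell)\,\varphi(x_{i+1}-x_i,\dots,x_{i+n}-x_i),\qquad T_1(\Xi)=\sum_i\ell^{-1}\phi(x_i/\ell).$$
Let $X_N$ be the normalized sum in the statement.

By Theorem 10 at $\eta=1$, the mean empirical spectral measure converges to $\rho$. Integrating term by term, with $\ell$ fixed, we obtain
$$\mathbb E\Big|X_N-\int_JT_\varphi(\Xi_E)\rho(E)\,dE\Big|\to0,\qquad\mathbb E\int_JT_1(\Xi_E)\rho(E)\,dE\to\int_J\rho .$$
Sample $E\in J$ independently, with density proportional to $\rho$. By (a), $\Xi_E\Rightarrow\mathrm{Sine}_1$. The mean of $T_1(\Xi_E)$ tends to $1=\mathbb ET_1(\mathrm{Sine}_1)$. So $T_1(\Xi_E)$ is uniformly integrable, and hence so is $T_\varphi(\Xi_E)$. Consequently
$$\limsup_N\mathbb E\Big|X_N-\varphi_{\rm GOE}\int_J\rho\Big|\le\mathbb E\big|T_\varphi(\mathrm{Sine}_1)-\varphi_{\rm GOE}\big|.$$
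The process $\mathrm{Sine}_1$ is ergodic, since its Pfaffian kernel decays at infinity. So the right side tends to $0$ as $\ell\to\infty$. ∎

## 7. Every energy: proofs of Theorems 2 and 3

Take $C_*=10^4$. If $d\ge N^c$, then Theorem 10 and the bound $Y_x\le N$ verify the hypothesis of Proposition 11(b). So for Theorems 2(a) and 3 we may assume $\sqrt{\log N}\le d=N^{o(1)}$. The event $\mathcal M$ that all degrees are at most $d^3$ then has probability $1-O(N^{-D})$ for every $D$.

### 7.1 One good neighbour suffices

Call $y$ *$\ell$-good* at $z$ if $|G_{yy}|\le\ell$ and $\operatorname{Im}G_{yy}\ge1/\ell$. On $\mathcal G(M)$, all but $2q^{1/2}N\le N/d$ vertices are $d^2$-good.

**Lemma 15.** Fix $0<\varepsilon<b<1$. Let $d^{5000}\le M=\Lambda^{50}\le N$, $d\le\ell\le\Lambda/2$ and $\theta\ge\Lambda^{-40}$. Let $\mathcal F$ be the event that $\mathcal M$ holds and all but $\theta N$ vertices are $\ell$-good. Then
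$$\mathbb P\big(\mathcal F,\ \deg x\ge bd,\ |G_{xx}|^2>\ell^4\operatorname{Im}G_{xx}\big)\le(C\theta)^{(b-\varepsilon)d}+\Lambda^{-\varepsilon d/2}.$$

*Proof.* Take $T=\{x\}$, and let $\mathcal A$ be the set of vertices that are $2\ell$-good for $\tilde G$. They are admissible. On $\mathcal F$, (7) gives $|\mathcal A^c|\le2\theta N$. Condition on a graph on $T^c$ with this property.

By the binomial tail bound, $B_0=S\setminus\mathcal A$ has fewer than $(b-\varepsilon)d$ elements, except with probability $(C\theta)^{(b-\varepsilon)d}$. Condition on $B_0$, and apply Lemma 8 to $S\cap\mathcal A$ with $j=\lceil\varepsilon d/2\rceil$.

If $\deg x\ge bd$, at least one neighbour survives. Then $W_x\ge(18\ell^3)^{-1}$, and (9) completes the proof. ∎

### 7.2 Vertices of low degree

Fix $b\in(0,1)$ and an integer $r\ge3$. Put
$$\mathcal L=\{x:\deg x<bd\},\qquad\mathcal D'=\operatorname{av}_xY_x\mathbf 1(Y_x>d^{C_*},\ x\notin\mathcal L).$$

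**Lemma 16.** Assume that $\tau=1$, or that $\tau=0$, $|E|\ge c$ and $b$ is small in terms of $c$ and $r$. With probability $1-O(N^{-r/3})$,
$$\mathcal D\le C\big(N^{-1}+d^{C_*+1}|\mathcal L|/N+d^3\mathcal D'\big). \tag{26}$$

*Proof.* A given set of $s=\lceil N/d^3\rceil$ vertices lies in $\mathcal L$ with probability at most $e^{-cds}$. There are at most $(ed^3)^s$ such sets. So we may assume $|\mathcal L|\le N/d^3$.

The probability that some set of $s\le N/d^3$ vertices spans at least $rs$ edges is at most
$$\sum_s\Big[\frac{eN}s\Big(\frac{esd}{2rN}\Big)^r\Big]^s\le\sum_s\big[e(s/N)^{r/3}\big]^s=O(N^{-r/3}).$$
Outside this event, every subgraph on $\mathcal L$ has a vertex of degree at most $2r$. So the graph on $\mathcal L$ can be oriented with out-degrees at most $2r$. Its in-degrees are at most $bd$, and Schur's test gives $\|A_{\mathcal L\mathcal L}\|\le2\sqrt{2rbd}$.

In either case of the lemma, it follows that $\|(H_{\mathcal L\mathcal L}-z)^{-1}\|\le C$ at $z=E+\mathrm i/N$. For $\tau=1$ this uses $V_x\le-(1-b)d/\sigma$ on $\mathcal L$.

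Now take Hilbert–Schmidt norms in the identity
$$(H_{\mathcal L\mathcal L}-z)G_{\mathcal L,\cdot}=I_{\mathcal L,\cdot}+\sigma^{-1}A_{\mathcal L\mathcal L^c}G_{\mathcal L^c,\cdot}.$$
The Ward identity and Cauchy–Schwarz give
$$\sum_{x\in\mathcal L}Y_x\le C+C\sum_{x\in\mathcal L}\ \sum_{y\sim x,\ y\notin\mathcal L}Y_y .$$
Split the last sum according to whether $Y_y>d^{C_*}$, and use $\mathcal M$. ∎

Since $\mathbb E(|\mathcal L|/N)^k\le\mathbb P(1\in\mathcal L)\le e^{-cd}$, only $\mathcal D'$ remains to be estimated.

### 7.3 Proof of Theorem 3

For $d^{5000}\le M\le N$, apply Proposition 9 and Lemma 15 with $\ell=d^2$, $\theta=2q^{1/2}$ and $\varepsilon=b/2$. By monotonicity, $Y_x\le M|G_{xx}(E+\mathrm iM/N)|$. Since $d^2\gg\log N\ge\log M$, for every $D$,
$$\mathbb P(x\notin\mathcal L,\ Y_x>M^2)\le e^{-cd^2}+M^{-cd}+O(M^{-D})=O(M^{-D}).$$
Hence $\mathbb E(\mathcal D')^k=O(d^{-\infty})$ for every $k$.

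Given $k$, apply Lemma 16 with $r=3(k+1)$, and use $\mathcal D\le N$ on its exceptional event. This gives $\mathbb E\mathcal D^k=O(1/d)$.

In the remaining case, $\tau=0$ and $d\gg\log N$, the set $\mathcal L$ is empty with probability $1-O(N^{-D})$, so the same bound holds. Proposition 11(b) completes the proof. ∎

### 7.4 Proof of Theorem 2(a)

By Theorem 3 and passage to subsequences, we may assume $d=O(\sqrt{\log N})$. Fix $\varepsilon>0$ small in terms of $\delta$. Define $\mathcal L$ with $b=1-\varepsilon$, and put $\theta_j=e^{-(1-j\sqrt\varepsilon)d}$.

Apply Lemma 15 with degree cutoff $2\varepsilon d$, $\ell=d^2$ and $\theta=1/d$. For all $d^{5000}\le M\le N$,
$$\mathbb P\big(\mathcal M\cap\mathcal G(M),\ \deg x\ge2\varepsilon d,\ |G_{xx}|^2>d^8\operatorname{Im}G_{xx}\big)\le d^{-\varepsilon d/2}. \tag{27}$$
In Steps 1–3 we work at the scale $M_1=\Lambda^{50}$, where $\Lambda=e^{10d/\varepsilon}$. Note that $M_1\le N$.

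*Step 1: few vertices have a large resolvent entry.* Chernoff's bound gives $\mathbb P(\deg x<2\varepsilon d)\le\theta_1$. By (27), Proposition 9 and Markov's inequality, the following event $\mathcal F_1$ holds w.o.p.: $\mathcal M\cap\mathcal G(M_1)$ holds, and all but $\theta_2N$ vertices satisfy $|G_{yy}|^2\le d^8\operatorname{Im}G_{yy}$. This inequality implies $|G_{yy}|\le d^8$ and $|\sigma+G_{yy}|\ge d^{-8}$.

*Step 2: few vertices have a small imaginary part.* Take $T=\{x\}$ and
$$\mathcal A=\{y:|\tilde G_{yy}|\le2d^8,\ |t_y|\le2d^8\},\qquad\mathcal A'=\{y\in\mathcal A:\operatorname{Im}\tilde G_{yy}\ge d^{-2}/2\}.$$
On $\mathcal F_1$, (7) gives $|\mathcal A^c|\le2\theta_2N$ and $|\mathcal A'|\ge(1-2/d)N$. Condition on such a graph on $T^c$.

Then $S\subset\mathcal A$, $S$ meets $\mathcal A'$, and $S$ is decoupled from $\emptyset$, except with probability at most
$$2d\theta_2+e^{2-d}+\Lambda^{-1}\le3d\theta_2 .$$
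Here we used Lemma 8 with $j=1$.

In that case $W_x\ge d^{-19}$ and, on $\mathcal M$, $|V_x-z-\Sigma_x|\le d^{20}$. By (9) and (10), $x$ is $d^{60}$-good. Thus $\mathbb P(\mathcal F_1,\ x\text{ is not }d^{60}\text{-good})\le3d\theta_2$. By Markov's inequality, the event $\mathcal F_2$ that $\mathcal M$ holds and all but $\theta_3N$ vertices are $d^{60}$-good holds w.o.p.

*Step 3: a union bound over vertices.* Lemma 15 with $b=1-\varepsilon$ gives
$$\mathbb P\big(\mathcal F_2,\ x\notin\mathcal L,\ |G_{xx}|>d^{240}\big)\le(C\theta_3)^{(1-2\varepsilon)d}+e^{-5d^2}\le N^{-1-\delta}.$$
The last inequality uses $d^2\ge(1+\delta)^2\log N$ and the smallness of $\varepsilon$. By monotonicity, w.o.p. we have $Y_x\le M_1d^{240}=e^{O(d)}$ simultaneously for all $x\notin\mathcal L$.

*Step 4: the lost mass.* Let $\mathcal F_3$ be the intersection of this last event with $\mathcal M\cap\mathcal G(d^{5000})$. It holds w.o.p. If $Y_x>d^{C_*}$, then $|G_{xx}|>d^8$ at the scale $M=d^{5000}$. So (27) gives
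$$\mathbb E[\mathcal D'\mathbf 1_{\mathcal F_3}]\le e^{O(d)}d^{-\varepsilon d/2}=O(d^{-\infty}).$$
By (26) with $r=3$, we have $\mathcal D\le1/d$ w.o.p. Proposition 11(a) completes the proof. ∎

### 7.5 Proof of Theorem 2(b)

Let $k=\lfloor d+\sigma E\rfloor$ and $E_N=(k+1-d)/\sigma$, so that $E_N\to E$. The Laplacian of a star with $k$ leaves has the eigenvalue $k+1$. So the multiplicity of $E_N$ is at least the number $X$ of connected components that are such stars. We have
$$\mathbb EX=N\binom{N-1}kp^k(1-p)^{(k+1)(N-k-1)+\binom k2}=Ne^{-(1+o(1))d^2}\ge N^{\delta-o(1)}.$$
Distinct components are disjoint, so
$$\mathbb EX(X-1)\le(1-p)^{-(k+1)^2}(\mathbb EX)^2=(1+o(1))(\mathbb EX)^2.$$
By Chebyshev's inequality, $X\ge N^{\delta/2}$ with probability tending to one. ∎
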